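\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{stmt}{}[section]
\newenvironment{theorem}{\begin{stmt}{\bf Theorem.}}{\end{stmt}}
\newenvironment{lemma}{\begin{stmt}{\bf Lemma.}}{\end{stmt}}
\newenvironment{proposition}{\begin{stmt}{\bf Proposition.}}{\end{stmt}}
\newenvironment{corollary}{\begin{stmt}{\bf Corollary.}}{\end{stmt}}
\newenvironment{assumption}{\begin{stmt}{\bf Assumption.}}{\end{stmt}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\sK}{\mathcal K}
\newcommand{\sS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
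\DeclareMathOperator{\Ram}{Ram}

\title{Endomorphisms of klt singularities and liftings of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14B05, 14G17, 14J45, 32H50}
\keywords{endomorphism, klt singularity, Frobenius lifting}

\begin{document}

\begin{abstract}
We show that a klt singularity with a non-invertible finite self-map admits Frobenius liftings modulo $p^2$, provided that the singularity is isolated or the map is contracting. We deduce that it is a quotient singularity if it is resolved by one divisor of Picard number one, or if it is an isolated threefold singularity whose link has finite $\pi_2$. Neither the singularity nor the map is assumed to be homogeneous.
\end{abstract}

\maketitle

\section{Introduction}

Let $x$ be a point of a normal complex variety $X$. An endomorphism of the singularity $(X,x)$ is a finite, non-invertible $\C$-algebra endomorphism $f$ of the completed local ring. It is contracting if $f^k(\mm)\subset\mm^2$ for some $k$. A polarised endomorphism of a projective variety induces a contracting endomorphism of the cone over any invariant subvariety. For totally invariant subvarieties of $\PP^n$ these cones are now known to be linear: the case of divisors in $\PP^3$ is due to H\"oring \cite{Hor17}, the general case to Luo--Meng \cite{LM26} and Matsuzawa--Yoshikawa \cite{MY26}.

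Behind this lies the question of which singularities have an endomorphism at all. For surfaces it was answered by Wahl \cite{Wah90} and Favre \cite{Fav10}. In higher dimension, Boucksom, de Fernex and Favre \cite[Thm.B]{BdFF12} showed that an isolated $\Q$-Gorenstein singularity with an endomorphism is log canonical, and klt if the map ramifies along a divisor (see also \cite{BH14}). A klt surface singularity is a quotient singularity, but from dimension three on the klt condition says much less. It is natural to expect that only finite quotients of toric singularities occur. Our main result establishes a strong arithmetic property of such quotients.

\begin{theorem}\label{main}
Let $(X,x)$ be a klt singularity with an endomorphism $f$. Suppose that the singularity is isolated or that $f$ is contracting. Then a general reduction of $(X,x)$ admits a Frobenius lifting modulo $p^2$.
\end{theorem}

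The product of an arbitrary klt singularity with a line shows that one of the two hypotheses is needed. The cone over an elliptic curve with complex multiplication shows that klt cannot be replaced by log canonical.

The advantage of a Frobenius lifting over $f$ is that liftings form an affine space. One can therefore take homogeneous components and leading terms, whereas the leading term of $f$ need not be finite. We do not prove the toric expectation in general, but we obtain the following cases.

\begin{theorem}\label{class}
Let $(X,x)$ be an isolated klt singularity of dimension $n\geq3$ with an endomorphism.
\begin{enumerate}
\item[(a)] Suppose that there is a projective resolution whose exceptional locus is a smooth divisor $E$ of Picard number one. Then $E\simeq\PP^{n-1}$, and $(X,x)$ is a cyclic quotient singularity.
\item[(b)] Suppose that $n=3$ and that the second homotopy group of the link is finite. Then $(X,x)$ is a quotient singularity.
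\item[(c)] Suppose that $(X,x)$ is a complete intersection. Then it is smooth or a threefold node.
\end{enumerate}
\end{theorem}

\begin{corollary}
If the vertex of a normal cone over a Fano manifold $V$ of Picard number one has an endomorphism, homogeneous or not, then $V$ is a projective space.
\end{corollary}

The special case of homogeneous maps is the classical conjecture on endomorphisms of $V$, for which we refer to \cite{HN11, KT25}.

Endomorphisms and Frobenius liftings are known to have parallel consequences: both imply Bott vanishing \cite{KT25, BTLM97}, and both are related to higher Du Bois singularities \cite{EDB26, KW24}. Theorem \ref{main} derives the one from the other. Its proof combines the descent of Frobenius liftings by the trace \cite{AWZ21} with the way test elements are used for strongly $F$-regular rings. The study of Frobenius liftings along rational curves goes back to \cite{AWZ21}, and Section \ref{sectionthree} uses a polynomial version of the orbifold curves of Li and Zhou \cite{LZ25}. Frobenius liftings of complete intersections are studied in \cite{Zda18, KW24, KT26}, so the new ingredient in (c) is only Theorem \ref{main}.

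\begin{center}
{\bf Notation and terminology.}
\end{center}

The term klt includes that $K_X$ is $\Q$-Cartier, and $\ld(v)$ denotes the log discrepancy of a valuation $v$. Any finite collection of varieties, morphisms and sheaves is defined over a finitely generated subring $\Lambda\subset\C$ that is smooth over $\Z$. We enlarge $\Lambda$ whenever necessary. A {\em reduction} is the base change along a homomorphism $\Lambda\to W:=W_2(k)$ with $k=\overline{\mathbb F}_p$. We indicate it by the subscript $W$, and its special fibre by the subscript $k$. The words {\em general} and {\em dense} refer to the corresponding closed points of $\Spec\Lambda$. A reduction of $(X,x)$ means the completion of $X_W$ at $x$.

\section{Frobenius liftings}

\subsection{Definition and differential forms}\label{subsectionxi}
A Frobenius lifting of a flat $W$-scheme $Y_W$ is an endomorphism $\tilde F$ that lifts the absolute Frobenius $F$ of $Y_k$ and is compatible with the Frobenius of $W$. On the smooth locus, say of dimension $n$, it defines a morphism
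$$
\xi=\tfrac1p\,d\tilde F: F^*\Omega^i\to\Omega^i .
$$
We write $\xi(\alpha)$ for $\xi(F^*\alpha)$. This form is closed, and the Cartier operator $C$ maps it to $\alpha$ (see \cite{BTLM97, AWZ21}). We record four consequences.
\begin{enumerate}
\item[(F1)] The map $\xi:\Omega^i\to F_*\Omega^i$ is a split injection. A retraction sends $\beta$ to the functional $\alpha\mapsto C(\beta\wedge\xi(\alpha))$ on $\Omega^{n-i}$.
\item[(F2)] The determinant $\det\xi$ defines a Frobenius splitting. In particular it vanishes to order at most $p-1$ along any divisor.
\item[(F3)] For a prime divisor $B$ the map $F^*\Omega^1|_B\to\Omega^1_B$ is generically surjective. Indeed, if $\alpha$ is an $(n-1)$-form with $\alpha|_B\neq0$, then $C(\xi(\alpha)|_B)\neq0$.
\item[(F4)] At a closed point where $\det\xi\neq0$, the cotangent space has only finitely many $\xi$-stable subspaces. Indeed $\xi$ is a $p$-linear bijection there, so every stable subspace is spanned by fixed vectors, and there are $p^n$ of these.
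\end{enumerate}

Suppose that $\tilde F$ is a Frobenius lifting of the completion of a positively graded ring $A$. For $a\in A_w$ keep only the component of weight $pw$ of $\tilde F(a)$. Since $\tilde F(a)\equiv a^p$ modulo $p$ and $p^2=0$, the result is multiplicative. Thus $A$ has a {\em homogeneous} Frobenius lifting, which induces one on $\operatorname{Proj}A$.

\subsection{Complete intersections}
We claim no novelty for the next statement (cf. \cite{Zda18, KW24, KT26}).

\begin{lemma}\label{lemmaci}
Let $(X,x)$ be an isolated complete intersection singularity of dimension $n\geq3$ whose general reduction has a Frobenius lifting. Then it is smooth or an ordinary double point.
\end{lemma}

\begin{proof}
Write $R_k=k[[x_1,\dots,x_N]]/(g_1,\dots,g_c)$, where the $g_i$ have order at least two. The module $\Omega$ of differentials has projective dimension at most one, so it is reflexive, and by (F1) it is a direct summand of $F^e_*\Omega$ for all $e$. The module $H^{n-1}_\mm(\Omega)$ has finite length, so $\mm$ annihilates $F^e_*H^{n-1}_\mm(\Omega)$ for $e\gg0$. Hence $\mm$ annihilates $H^{n-1}_\mm(\Omega)$ and its dual $\operatorname{Ext}^1(\Omega,R_k)$.

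This means that the Jacobian matrix $R_k^N\to R_k^c$ has image $\mm R_k^c$. The latter module needs $cN$ generators, so $c\leq1$. If $c=1$, the partial derivatives of $g_1$ generate $\mm$, and the Hessian is non-degenerate.
\end{proof}

\section{Proof of the main theorem}

Let $R$ be the henselisation of $\sO_{X,x}$. By Artin approximation \cite{Art69} there is an endomorphism of $R$ that agrees with $f$ to high order. It is again finite and non-invertible, and contracting if $f$ is. From now on we assume that $f$ is an endomorphism of $R$. We call an additive map $\varphi:R\to R$ {\em $f^{-1}$-linear} if $\varphi(f(a)b)=a\varphi(b)$ for all $a,b$.

\begin{lemma}\label{lemmasplit}
In the situation of Theorem \ref{main}, after replacing $f$ by an iterate, there are an element $c\in\mm$ vanishing on the singular locus and an $f^{-1}$-linear map $\varphi$ with $\varphi(c)=1$.
\end{lemma}

\begin{proof}[Proof for isolated singularities]
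The \'etale fundamental group of the punctured spectrum is finite \cite{Xu14}. Since $\deg f^j\to\infty$, the ramification divisor $\Ram_f$ is not zero. Thus the divisors $\Ram_{f^j}\sim K_X-f^{j*}K_X$ increase strictly with $j$. Their classes are killed by the index of $K_X$, and by the same finiteness theorem there are only finitely many such classes. Hence
$$
\Ram_{f^l}-\Ram_{f^j}=\operatorname{div}(c)
$$
for some $j<l$ and $c\in\mm$. The trace of $f^l$ maps $\sO(\Ram_{f^l})$ to $R$, so we can take $\varphi(b)=\Tr(b/c)/\deg f^l$.

{\em Proof for contracting maps.} Choose any non-zero $c\in\mm$ vanishing on the singular locus, and set $n=\dim X$. By the Izumi inequality \cite{Li18} there is a constant $M$ such that
$$
v(g)\leq M\ld(v)\ord_x(g)
$$
for all non-zero $g\in R$ and all divisorial valuations $v$ over $\Spec R$.

View $f^l$ as a finite extension $R\subset R'$, and $c$ as an element of $R'$. Let $Z$ be the normalisation of $\Spec R$ in the Galois closure. Let $c_1,\dots,c_d$ be the conjugates of $c$, let $\fa$ be the ideal they generate, and let $e_j\in R\cap\fa^j$ be their elementary symmetric functions.

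Fix a divisorial valuation $w$ of $R'$ centred at the closed point. If $\ord_x(e_j)\geq j/(nM)$ for all $j$, the equation $\prod(c-c_i)=0$ gives $w(c)\geq w(f^l(\mm))/(nM)$. This fails for $l\gg0$, because $f$ is contracting. For such $l$ we thus have $\ord_x(e_j)<j/(nM)$ for some $j$, and therefore
$$
n\,v(\fa)\leq n\,v(e_j)/j<\ld(v)
$$
for every divisorial valuation $v$ over $Z$. Here $\ld(v)$, computed on $X$, is also the log discrepancy for the pair $(Z,-\Ram)$, where $\Ram$ is the ramification divisor of $Z$. So $1$ lies in the fractional multiplier ideal $\mathcal J(Z,-\Ram;\fa^n)$. By Skoda's theorem \cite[\S9.6]{Laz04},
$$
\mathcal J(Z,-\Ram;\fa^n)=\fa\cdot\mathcal J(Z,-\Ram;\fa^{n-1})\subset\fa\cdot\sO_Z(\Ram).
$$
Write $1=\sum c_ih_i$ with $h_i\in\sO_Z(\Ram)$. One of the traces $\Tr(c_ih_i)\in R$ is a unit. After conjugating, $\Tr(ch)$ is a unit for some $h\in\sO_Z(\Ram)$, and we set $\varphi(b)=\Tr(bh)/\Tr(ch)$.
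\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The data of Lemma \ref{lemmasplit} are given by a finite morphism $X_1\to X_2$ between affine \'etale neighbourhoods of $x$, a function $c$ such that $X_1\setminus\{c=0\}$ is smooth, and a homomorphism of $\sO(X_2)$-modules. We spread them out over $\Lambda$. For a general reduction we obtain a flat complete local $W$-algebra $R_W$, a finite $W$-algebra endomorphism $f$, and an $f^{-1}$-linear map $\varphi$ with $\varphi(c)=1$.

Set $P(a,b)=((a+b)^p-a^p-b^p)/p\in\Z[a,b]$, and write the Frobenius of $W$ as $\lambda\mapsto\lambda^p+p\delta(\lambda)$. For $h\in R_k$, an {\em $h$-derivation} (cf. \cite{DKRZ19}) is a map $D:R_W\to R_k$ such that $D|_W=h\delta$ and
$$
D(a+b)=D(a)+D(b)-hP(a,b),\qquad D(ab)=a^pD(b)+b^pD(a).
$$
If $D$ is a $1$-derivation, then $a\mapsto a^p+pD(a)$ is a Frobenius lifting. The conditions are linear in $(h,D)$, so the elements $h$ for which an $h$-derivation exists form an ideal $\cc\subset R_k$. We have to show that $1\in\cc$.

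If $D$ is an $h$-derivation, then $\varphi\circ D\circ f$ is a $\varphi(h)$-derivation, by the $f^{-1}$-linearity of $\varphi$. Thus
\begin{equation}\label{stable}
\varphi(\cc)\subset\cc .
\end{equation}
The smooth affine scheme $X_{1,W}\setminus\{c=0\}$ has a Frobenius lifting, hence a $1$-derivation $D_0$. For $N\gg0$ the $c^N$-derivation $c^ND_0$ takes regular values on generators of $\sO(X_{1,W})$, and so on the whole ring. It is continuous at $x$, so it extends to $R_W$. Therefore $c\in\sqrt\cc$.

Let $Z\subset\Spec R_k$ be the zero set of $\cc$, and denote the induced self-map of $\Spec R_k$ again by $f$. We claim that $f(Z)=Z$.

{\em Proof of the claim.} If $f(a)\in\cc$, then $a=\varphi(cf(a))\in\cc$ by \eqref{stable}. Since $f$ is finite, this says that $Z\subset f(Z)$. So every irreducible component $Z_i$ lies in the image of a component $Z_{s(i)}$. If $i$ is periodic under $s$, then $Z_i=f(Z_{s(i)})$ for reasons of dimension, so $f$ permutes the components with periodic index. An arbitrary $Z_i$ lies in $f^m(Z_{s^m(i)})$, which for $m\gg0$ is such a component. Hence all indices are periodic, and the claim follows.

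By the claim all the $f^j(c)$ lie in $\sqrt\cc$. Thus $c\,f(c)\cdots f^{N-1}(c)\in\cc$ for $N\gg0$. The map $\varphi^N$ sends this product to $1$, and we conclude by \eqref{stable}.
\end{proof}

\section{Singularities resolved by one divisor}

The trivial summands of the cotangent bundle along a covering family of rational curves usually vary with the curve. We show that a Frobenius lifting forces them to come from a single subsheaf.

\begin{proposition}\label{propweb}
Let $S$ be a normal projective variety. Suppose that its smooth locus $S^\circ$ is simply connected and has a Frobenius lifting for a dense set of reductions. Let $\gamma:\PP^1\times\sK\to S^\circ$ be a dominant morphism, with $\sK$ smooth and irreducible, in one of the following situations.
\begin{enumerate}
\item[(I)] $S$ is smooth, and $\sK$ is a component of minimal degree of the scheme of free rational curves.
\item[(II)] $S$ is a surface, and $\gamma_\kappa^*T_S\simeq\sO(d)\oplus\sO$ with $d>0$ for all $\kappa\in\sK$.
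\end{enumerate}
Let $b$ be the number of trivial summands of $\gamma_\kappa^*T_S$ for general $\kappa$. Then there is a subsheaf $N\subset\Omega_{S^\circ}$ of rank $b$ whose determinant has degree zero on $\gamma_\kappa$.
\end{proposition}

\begin{proof}
A section of $\gamma_\kappa^*\Omega_S$ pairs to a constant with any infinitesimal deformation of $\gamma_\kappa$. So it annihilates the tangent vectors of the curve and the deformations that fix a point. In case (II) it follows that only finitely many image curves pass through any point. Thus in both cases a general curve avoids a given set of codimension two (for (I) see \cite[II.3.7]{Kol96}).

{\em Step 1. A finite cover.} For general $\kappa$, the sections of $\gamma_\kappa^*\Omega_S$ generate a trivial subbundle $N_\kappa$ of rank $b$. This defines a rational map from $\PP^1\times\sK$ to the Grassmann bundle of $\Omega_{S^\circ}$. Let $L$ be the function field of the closure of its image. In a reduction, $\xi$ maps sections of $\gamma_\kappa^*\Omega$ to sections, so it preserves $N_\kappa$. By (F4) the image is generically finite over $S$ in the reduction, hence also over $\C$.

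Let $S'\to S$ be the normalisation in $L$, and $N$ the tautological saturated subsheaf of the pull-back of $\Omega_{S^\circ}$. The morphism $\gamma$ lifts to $S'$. It is enough to show that $S'\to S$ is unramified along every prime divisor $B'$. Indeed, we then have $S'=S$ by purity and simple connectedness, and $\gamma_\kappa^*N=N_\kappa$ for general $\kappa$.

{\em Step 2. Leaves.} The lifted curves through a general point of $S'$ sweep out a closed set of codimension $b$. This is clear in case (II). In case (I) these curves form a proper family by minimality, and the deformations fixing a point generically span $N_\kappa^\perp$. The swept set is tangent to $N^\perp$. Hence there is a dominant rational map $q:S'\dashrightarrow Q$ such that $N=q^*\Omega_Q$ generically, and the closure of a general fibre is a union of lifted curves.

Suppose that $B'$ dominates $Q$. Then a general point of $B'$ lies on a lifted curve. In case (I) the morphism $\gamma$ is smooth, so $B'$ is unramified. In case (II), pass to a reduction. A general curve is not contained in the divisor of $\det\xi$. So $\xi:F^*N_\kappa\to N_\kappa$ is an injective map of trivial bundles on $\PP^1$, hence an isomorphism. We are left with two possibilities:
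\begin{enumerate}
\item[(H)] $\xi_N:F^*N\to N$ is invertible at the generic points of $B'_k$;
\item[(V)] there is $s\in\C(Q)$ with $\ord_{B'}(s)\neq0$.
\end{enumerate}

{\em Step 3. The local computation.} Suppose that the ramification index $e$ is at least two. Choose a general reduction with a Frobenius lifting. Let $O_0\subset O$ be the strict henselisations at a generic point of the image $B$ of $B'_k$ and at a point of $B'_k$ above it. The extension is tame, so $O=O_0[t]$, where $t^e=z$ is an equation of $B$. Normalise the valuation $\nu$ by $\nu(z)=1$, and let $\tau$ generate the Galois group. Since $L$ is generated by the Pl\"ucker coordinates of $N$, the saturated $\xi$-stable submodules $N$ and $\tau N$ of $\Omega:=\Omega_S\otimes O$ are distinct.

Let $u:N\to\Omega/\tau N$ be the natural map, and $\nu(u)$ the least valuation of its entries. In a suitable basis defined over $O_0$, the module $N$ is the graph of a matrix $\Phi$ over $O$, and $u=\Phi-\tau\Phi$. Expanding $\Phi$ in $1,t,\dots,t^{e-1}$ shows that $\nu(u)$ is positive and not an integer.

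Since $u$ commutes with $\xi$, we have $\nu(u\circ\xi_N)\geq p\nu(u)$. Multiplying by the adjugate of $\xi_N$ and using (F2), we get
$$
(p-1)\nu(u)\leq\nu(\det\xi_N)\leq\nu(\det\xi)\leq p-1 .
$$
This excludes (H), and shows that $0<\nu(u)<1$.

In case (V) we may assume that $p$ does not divide $\ord_{B'}(s)$. Writing $s$ as a power of $t$ times a unit, we see that a unit multiple $\eta\in N$ of $z\,ds/s$ satisfies $\eta\equiv dz$ modulo $z\Omega$. The same holds for $\tau\eta\in\tau N$, so $\nu(u(\eta))\geq1$. The fibre of $N$ contains $dz$, so its image in $\Omega_B$ has dimension $b-1$. By (F3) the kernel of $F^*\Omega|_B\to\Omega_B$ has dimension one, so $F^*N$ maps onto this image. Nakayama's lemma gives $N=\xi(F^*N)+O\eta$. Hence $\nu(u)\geq\min(p\nu(u),1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}, (a) and (c)]
Let $\tilde X\to X$ be the resolution in (a). The line bundle $H=\sO_E(-E)$ is ample, and $E$ is Fano because $X$ is klt. Let $\sK$ be a component of minimal degree of the scheme of free rational curves on $E$, and define $b$ and $N_\kappa$ as above. If $b=0$, every free rational curve has anticanonical degree at least $\dim E+1$, so $E\simeq\PP^{n-1}$ by \cite{CMSB02}. By Grauert's criterion \cite{Gra62}, the singularity is then the cone over a Veronese embedding.

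Suppose that $b>0$. It suffices to find a subsheaf $N\subset\Omega_E$ as in Proposition \ref{propweb}. Indeed $\det N$ is then trivial, contrary to $H^0(E,\Omega^b_E)=0$.

Take a general reduction and a Frobenius lifting of $R_W$. It induces a lifting on the complement of $E_W$ in $\tilde X_W\times_{X_W}\Spec R_W$. Cover $\tilde X_W$ by affine open sets carrying Frobenius liftings that send an equation of $E_W$ to its $p$-th power. These local liftings differ from each other by regular sections of $F^*T_{\tilde X}(-\log E)$. They differ from the given lifting by sections that may have poles along $E$.

If there are no poles, the given lifting induces one on $E_W$. If this happens for a dense set of reductions, we apply Proposition \ref{propweb}.

Otherwise the leading terms glue to a non-zero section of the bundle $F^*T_{\tilde X}(-\log E)|_E\otimes H^{-m}$ with $m>0$. Since $H^{-m}$ has no sections, we obtain a non-zero section of $F^*T_E\otimes H^{-m}$. Along a general curve this section is annihilated by $F^*N_\kappa$. So the spaces $N_\kappa$ at a general point do not span the cotangent space, and the same is true over $\C$.

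The spaces $N_\kappa^\perp$ are the affine tangent spaces of the variety of minimal rational tangents. Its components are therefore cones with a common vertex. They are then linear \cite[\S4]{Ara06}, and linear components are disjoint \cite[Prop.2.2]{Hwa07}; see the proof of \cite[Prop.2.7]{ADK08}. So there is only one space $N_\kappa$ at a general point, and this defines $N$. Part (a) is proved.

For (c), Lemma \ref{lemmaci} leaves only ordinary double points, and those of dimension at least four are excluded by (a).
\end{proof}

\section{Threefolds}\label{sectionthree}

We prove Theorem \ref{class}(b). The link has finite fundamental group \cite{Bra21}, and $f$ lifts to the universal cover. The link of this cover has $H^2(\cdot,\Z)=0$, so its completed local ring is factorial \cite{Fle81}. It remains to derive a contradiction from the following.

\begin{assumption}\label{assume}
The isolated klt threefold singularity $(X,x)$ is not smooth and has an endomorphism. Its link is simply connected, and its completed local ring $\hat R$ is factorial.
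\end{assumption}

The node is not factorial, so by Theorem \ref{class}(c) the singularity is {\em not a complete intersection}. Moreover every vector field vanishes at $x$, since derivations preserve the singular locus.

\subsection{The grading}

\begin{lemma}
Under Assumption \ref{assume}, the ring $\hat R$ is the completion of a positively graded ring $A$ with $A_0=\C$.
\end{lemma}

\begin{proof}
{\em Step 1. A $\Z$-grading.} Let $\omega$ generate the canonical module, and let $\pi$ be a resolution with exceptional set $E$. The spectral sequence
$$
E_1^{ij}=(R^j\pi_*\Omega^i)^\wedge_x\Rightarrow H^{i+j}(E,\C)
$$
of \cite{Har75} has finite-dimensional terms for $j>0$. So the differentials of reflexive $2$-forms have finite codimension in $\hat R\omega$. They form a closed subspace by linear compactness, hence they contain $\mm^N\omega$ for some $N$.

Since $f$ is ramified, we have $f^{N*}\omega\in\mm^N\omega$. Taking the trace, we see that $\omega$ is exact. Thus there is a vector field $\theta$ with $L_\theta\omega=\omega$.

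If $\theta$ were nilpotent on $\mm/\mm^2$, then $L_\theta$ would be topologically nilpotent on K\"ahler $3$-forms, whose image contains $\mm^j\omega$ for $j\gg0$. But $L_\theta$ would also be unipotent on $\mm^j\omega/\mm^{j+1}\omega$. So the semisimple part of $\theta$ \cite{SW81} is not zero. Applying a suitable $\Q$-linear form to its eigenvalues gives a non-trivial $\Z$-grading.

Let $A=\bigoplus A_i$ be the sum of the weight spaces, where we may assume that the weights generate $\Z$. The ring $A$ is finitely generated over the complete local ring $A_0$, and its completion is $\hat R$. Its homogeneous primes of height one are principal, and $\Spec A$ is regular away from $x$. Up to reversing the grading, the next two steps cover all cases with $A_0\neq\C$. In each of them we show that $A$ is a complete intersection, which is a contradiction.

{\em Step 2. No negative weights.} If $\dim A_0=2$, then $A_{>0}$ is principal, so $A=A_0[y]$. Since the singularity is isolated, $A$ is regular.

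If $\dim A_0=1$, then $A_0=\C[[t]]$ and $t$ is prime in $A$. The regular graded ring $A[1/t]$ is a polynomial ring over $\C((t))$ in elements $y_1,y_2\in A\setminus tA$ of coprime weights $a,b$. Let $u,v$ be an $A_0$-basis of $A_{ab}$. The monomials
$$
y_1^iy_2^ju^rv^s\qquad(i<b,\ j<a)
$$
form a basis of $A[1/t]$. Those of a given weight have the same $i,j$ and $r+s$. They remain independent modulo $t$, because $A/tA$ is a domain and binary forms split over $\C$. So they form an $A_0$-basis of $A$. Thus $A$ is the quotient of $A_0[y_1,y_2,u,v]$ by the two equations that express $y_1^b$ and $y_2^a$ in terms of $u,v$.

{\em Step 3. Weights of both signs.} Now $A_0$ is a rational surface singularity, being a direct summand of $A$, so it is $\Q$-factorial. Suppose that the ideals generated by $A_{<0}$ and by $A_{>0}$ both have height at least two. Outside their zero sets every orbit is a whole fibre over $\Spec A_0$. So a homogeneous prime $y$ of non-zero weight defines the only divisor that maps into a certain curve of $\Spec A_0$. A power of $y$ is then associated to an element of $A_0$, which is absurd.

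We may therefore assume that a prime $y$ divides all elements of negative weight. Its weight is negative, say $-m$. Then $B=A/(y-1)=\bigoplus_{0\leq i<m}A_i$ is a complete local ring of dimension two. It is regular because $A[1/y]$ is. Filter $B$ by the images of the spaces $\bigoplus_{i\geq j}A_i$. The associated graded ring is the two-dimensional domain $A/(y)$, so the filtration comes from a divisorial valuation of $B$. The graded ring of such a valuation is a complete intersection. This is clear if the centre is a curve, and otherwise it is the presentation by key polynomials \cite[\S8]{Spi90}, \cite[Ch.2]{FJ04}. Hence $A$ is a complete intersection.
\end{proof}

From now on $X=\Spec A$ and $U=X\setminus\{x\}$. Let $\sS=[U/\Gm]$ be the quotient orbifold and $S$ its coarse space, and let $r>0$ be the weight of $\omega$. The manifold $U$ is simply connected. As $A$ is factorial with rational singularities, $\sS$ has the Hodge numbers of $\PP^2$. By Theorem \ref{main} and Subsection \ref{subsectionxi}, a general reduction of $A$ has a homogeneous Frobenius lifting.

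\begin{lemma}\label{lemmamirror}
No element $\zeta\neq1$ of $\Gm$ fixes a divisor in $U$ pointwise.
\end{lemma}

\begin{proof}
We first show that $H^1(U,T_U)\simeq H^1(U,\Omega^2_U)$ vanishes. In a reduction this space is finite-dimensional, and by (F1) its part of weight $w$ injects into its part of weight $pw$. So only the weight zero can occur, and by semicontinuity the same holds over $\C$. In weight zero we use the exact sequence
$$
0\to\Omega^2_\sS\to\Omega^2_U\to\Omega^1_\sS\to0
$$
on $\sS$. We have $H^1(\Omega^2_\sS)=0$. The connecting map on $H^1(\Omega^1_\sS)\simeq\C$ is the product with an ample class, so it is injective.

Suppose now that $\zeta$ fixes the prime divisor $D=\{y=0\}$ of $U$. Then $D$ is smooth, and the eigenspaces of $\zeta$ split the map $dy:T_U|_D\to\sO_D$. Since $T_U(-D)\simeq T_U$, the splitting extends to a vector field $\theta$ with $\theta(y)\equiv1$ modulo $y$. This field does not vanish at $x$, a contradiction.
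\end{proof}

Thus $S$ is a log del Pezzo surface with class group $\Z$. Its smooth locus $S^\circ$ is the quotient of the set where $\Gm$ acts freely, so $S^\circ$ is simply connected.

\subsection{Polynomial curves}
A {\em polynomial curve} is a non-constant morphism $\gamma:\A^1\to U$. Such curves exist, since $S^\circ$ contains a complete rational curve by the theorem of Keel and McKernan \cite{KM99}. Let $x_i$ be generators of $A$ of weights $w_i$. The {\em slope} and the {\em leading term} of $\gamma$ are
$$
\lambda=\max_i\frac{\deg(x_i\circ\gamma)}{w_i},\qquad e=\lim_{t\to\infty}t^{-\lambda}\cdot\gamma(t)\in U .
$$

Write $\lambda=\ell/m$ in lowest terms. After the substitution $t=\tau^m$ the curve extends to a morphism $\bar\gamma:\PP^1\to\sS$. Every $\Gm$-equivariant bundle on $U$ pulls back to a $\mu_m$-equivariant bundle on $\PP^1$. We have an equivariant splitting
$$
\bar\gamma^*T_U\simeq\sO(ma_1)\oplus\sO(ma_2)\oplus\sO(ma_3),\qquad a_1\geq a_2\geq a_3 .
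$$
Define the degree of a section of $\gamma^*T_U$ as its pole order at $\tau=\infty$, divided by $m$. The splitting gives a $\C[t]$-basis $\nu_i$ of these sections such that $\sum g_i\nu_i$ has degree $\max(\deg g_i-a_i)$.

Let $\epsilon$ be the Euler field. The derivative $\gamma'$ has degree $-1$, and $\lambda\epsilon-t\gamma'$ has negative degree. These two sections are independent, because $\gamma$ cannot lie in an orbit. Hence $a_2>0$, and one of the $a_i$ is a positive integer. The number of integers among the $a_i$ is the dimension of the fixed space of $\exp(2\pi i\lambda)$ on $T_{U,e}$. By Lemma \ref{lemmamirror} we obtain
\begin{equation}\label{integer}
a_3=0\quad\Longrightarrow\quad\lambda\in\Z .
\end{equation}

\begin{lemma}\label{lemmanef}
Every polynomial curve has $a_3\geq0$.
\end{lemma}

\begin{proof}
Suppose that $\alpha:=-ma_3>0$. Let $\Sigma=\{g=0\}$ be the closure of $\Gm\cdot\gamma(\A^1)$, and let $d$ be the weight of $g$. The subbundle $\sO(\alpha)\subset\bar\gamma^*\Omega_U$ annihilates $\epsilon$ and $\gamma'$, so it is generically spanned by $dg$.

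Pass to a general reduction with a homogeneous lifting. Since $p$-th powers are constants for jets of order less than $p$, the map $\xi$ induces an equivariant linear map from $F^*\Omega_U$ to the bundle of $(p-2)$-jets of $1$-forms. That bundle has a filtration with quotients $\operatorname{Sym}^j\Omega_U\otimes\Omega_U$ for $j\leq p-2$. Its pull-back to $\PP^1$ is thus an extension of line bundles of degree at most $(p-1)\alpha$, and $F^*\sO(\alpha)$ maps to zero. By homogeneity $\xi(dg)$ is divisible by $g^{p-1}$.

Hence $g^{p-1}$ divides $\det\xi$, which has weight $(p-1)r$, and so $d\leq r$. By (F2) the reduction of the pair $(X,\Sigma)$ is $F$-pure. Therefore $(X,\Sigma)$ is log canonical \cite{HW02}.

{\em The case $d<r$.} Let $E$ be the exceptional divisor of the weighted blow-up $X'\to X$, and $\Sigma'$ the strict transform of $\Sigma$. Since $X'$ is an orbifold line bundle over $\sS$, the pair $(X',\Sigma'+E)$ is log canonical. So every divisor $v$ centred at $x$ satisfies
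$$
\ld(v)-v(g)\geq(r-d)\,v(E)>0 .
$$
The left side is an integer, whence $\ld(v)\geq2$. Thus $X$ is terminal and Gorenstein, so it is a hypersurface \cite{Rei83}. This is a contradiction.

{\em The case $d=r$.} The homogeneous log canonical divisor $\Sigma$ has normal crossings in $U$. The form $\xi(dg)/g^p$ is closed with a simple pole, so it is logarithmic. Since $\det\xi$ is a constant multiple of $g^{p-1}$, the map $\xi$ extends to an isomorphism
$$
F^*\Omega_U(\log\Sigma)\to\Omega_U(\log\Sigma).
$$
The corresponding bundle on $S^\circ_k$ is therefore trivialised by a finite \'etale cover. This cover is tame along the exceptional curves of a resolution, because the singularities of $S_k$ are quotients by groups of order prime to $p$. Since $S^\circ$ is simply connected, the cover is trivial \cite[XIII.2]{SGA1}.

So $\Omega_U(\log\Sigma)$ has three independent sections of weight zero in a general reduction, and hence over $\C$. Such a section has a constant residue along the irreducible divisor $\Sigma$, and a constant contraction with $\epsilon$. If both constants vanish, it lies in $H^0(\sS,\Omega^1_\sS)=0$. There are thus at most two independent sections, a contradiction.
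\end{proof}

The slopes form a discrete set, and from now on $\lambda$ is the smallest one. Let $M_e$ be the space of polynomial curves with slope $\lambda$ and leading term $e$. Let $\overline M_e$ be its closure in the affine space of the coefficients of the polynomials $x_i\circ\gamma$.

\begin{lemma}\label{lemmaclosure}
Every point of $\overline M_e\setminus M_e$ is one of the maps $\gamma_c(t)=(t-c)^\lambda\cdot e$ with $c\in\C$.
\end{lemma}

\begin{proof}
Such a point is the specialisation of a curve $\gamma\in M_e(K)$ with integral coefficients, where $K$ is the field of Puiseux series. For $z\in K$ set
$$
h(z)=\max_i|x_i(\gamma(z))|^{1/w_i}>0 .
$$
By the ultrametric inequality, $h$ does not increase if we replace $z$ by the nearest zero of a non-zero polynomial $x_i\circ\gamma$. So $h$ attains its minimum $h_0$ at some point $z_0$.

Write $x_i\circ\gamma=\sum c_{ij}(t-z_0)^j$, and let $\rho$ be the largest number such that $|c_{ij}|\rho^j\leq h_0^{w_i}$ for all $i,j$. Choose $s,\beta\in K$ with $|s|=h_0$ and $|\beta|=\rho$. The curve $s^{-1}\cdot\gamma(z_0+\beta t)$ has integral coefficients. Its specialisation is non-constant by the choice of $\rho$, and it avoids $x$ because $h\geq h_0$. By minimality its slope is $\lambda$. So one of the top coefficients $s^{-w_i}\beta^{\lambda w_i}x_i(e)$ is a unit, that is, $h_0=\rho^\lambda$. Hence
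$$
|c_{ij}|\leq\rho^{\lambda w_i-j}.
$$
Since $\gamma$ is integral with leading term $e$, we have $h_0\leq1$ and $|z_0|\leq1$. If $\rho=1$, the specialisation of $\gamma$ avoids $x$, so it lies in $M_e$. If $\rho<1$, it is $\gamma_c$, where $c$ is the residue of $z_0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{class}(b)]
Suppose first that some non-empty $M_e$ consists of curves with $a_3>0$. Then $H^1(\PP^1,\bar\gamma^*T_U(-\infty))=0$ for these curves. So $M_e$ is smooth, and its tangent space consists of the sections of negative degree. The $\nu_i$ are among these, so the evaluation $\gamma\mapsto\gamma(0)$ is a submersion on $M_e$.

The action $(s*\gamma)(t)=s^\ell\cdot\gamma(s^{-m}t)$ contracts $\overline M_e$ to $\gamma_0$, and the evaluation $\overline M_e\to X$ is homogeneous. By Lemma \ref{lemmaclosure} its fibre over $x$ is $\{\gamma_0\}$, so it is finite. By the same lemma it is \'etale over $U\setminus\Gm e$, which is simply connected. As $X$ is normal, each irreducible component of $\overline M_e$ maps isomorphically to $X$. The translations of $\A^1$ act on this component and move $\gamma_0$. This is impossible, since $x$ is the only singular point of $X$.

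By Lemma \ref{lemmanef}, every non-empty $M_e$ thus contains a curve with $a_3=0$. By \eqref{integer} the slope $\lambda$ is an integer. Since all the $a_i$ are non-negative, the curves of slope $\lambda$ deform freely, and their leading terms fill an open subset of $U$. So there is an irreducible family of curves $\bar\gamma:\PP^1\to\sS$ with $a_3=0$ that dominates $S$.

The section of $\bar\gamma^*\Omega_U$ annihilates all vector fields of negative degree, hence also $\epsilon$. Therefore
$$
\bar\gamma^*T_\sS\simeq\sO(a_1+a_2)\oplus\sO .
$$
As at the start of the proof of Proposition \ref{propweb}, only finitely many image curves pass through any point. So a general member lies in $S^\circ$, and case (II) of that proposition applies. It yields an invertible subsheaf of $\Omega_{S^\circ}$ of degree zero. This sheaf is trivial, contrary to $H^0(\sS,\Omega^1_\sS)=0$.
\end{proof}

\end{document}
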